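\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Span}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{Key varieties and double covers above the line $K^2=4\chi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a minimal surface of general type with $K^2\le(\frac{21}{5}-\varepsilon)p_g$ and large $p_g$ either has a fibration of bounded genus or is a double cover of a surface with small geometric genus. Nothing is assumed about the irregularity, the fundamental group, the canonical map or the curves on the surface.

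The proof has three steps. We cut the surface with two canonical curves having many singular points in common and show that their remaining intersection points lie on a curve of low degree. These curves sweep out a $3$-fold, which turns out to be ruled by lines. Finally, a general line of the ruling joins exactly two moving points of the surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a minimal complex surface of general type, with invariants $K^2$, $p_g$ and $\chi$. We call $S$ a \emph{double cover} if it has an involution. A \emph{fibration of genus $g$} is a morphism from $S$ onto a curve with connected fibres of genus $g$. Since Castelnuovo it has been understood that a small ratio $K^2/p_g$ forces structures of these two kinds. If $K^2<3p_g-7$, the canonical map is a double cover of a ruled surface \cite{Be}, and on the Noether line there is Horikawa's complete classification \cite{Ho}.

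Reid proposed to extend this picture to the region $K^2<4\chi$. He conjectured that surfaces well inside it have fibrations of small genus \cite{R2}, and that throughout it the algebraic fundamental group is finite or commensurable with that of a curve \cite{R1}. See \cite{MP} for the case $K^2\le3\chi$.

For surfaces of maximal Albanese dimension one can go further. Pardini proved the Severi inequality $K^2\ge4\chi$ \cite{P}, and equality characterizes certain double covers of abelian surfaces \cite{BPS,LZ}. Lu and Zuo showed that such a surface is still a double cover when $K^2<\frac92\chi$ \cite[Theorem~3.1]{LZ}. Recently Du and Ling proved that $K^2\ge6\chi$ if the Albanese map is birational \cite{DL}. All these proofs use \'etale covers induced by isogenies of the Albanese variety, and so they do not apply to simply connected surfaces.

This article gives a structure theorem for \emph{all} minimal surfaces with large $p_g$ in a sector which extends above the line $K^2=4\chi$.

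\begin{theorem}\label{thm: main}
For every $\varepsilon>0$ there is a constant $c$ with the following property. Let $S$ be a minimal surface of general type with
\[
p_g\ge c\qquad\text{and}\qquad K^2\le\Big(\frac{21}{5}-\varepsilon\Big)p_g .
\]
Then $S$ has a fibration of genus at most $c$, or it has an involution $\sigma$, central in $\Aut(S)$, such that
\begin{equation}\label{eq: main}
p_g(S/\sigma)\le\tfrac32\,(K^2-4p_g)+\varepsilon p_g .
\end{equation}
\end{theorem}

Close to the line $K^2=4\chi$ the quotient can be identified. If the fundamental group is infinite, the hypothesis that $p_g$ is large can be dropped.

\begin{corollary}\label{cor: line}
For every integer $e$ there is a constant $c$ with the following property. A minimal surface of general type with $\chi\ge c$, $K^2\le4\chi+e$ and no fibration of genus at most $c$ is a double cover of a surface of Kodaira dimension at most $0$. If its canonical map is birational, then the quotient is birational to a K3 or an abelian surface and $K^2\ge4\chi-16$, with equality only in the K3 case.
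\end{corollary}

\begin{corollary}\label{cor: pi1}
Let $S$ be a minimal surface of general type with $K^2<\frac{21}{5}\chi$ and $\pi_1^{\rm alg}(S)$ infinite. Then either $S$ has a fibration whose general fibre has finite image in $\pi_1^{\rm alg}(S)$, or $K^2\ge4\chi$ and $S$ is a double cover.
\end{corollary}

Below slope $4$ these statements give the qualitative content of Reid's predictions, since the right hand side of (\ref{eq: main}) becomes negative. Our concern is with what happens from slope $4$ upwards.

We do not make $c$ explicit, and we do not expect $\frac{21}5$ to be optimal. It cannot be replaced by a number larger than $\frac{24}5$. Indeed, the cyclic triple plane branched on a general curve of degree $3a$ has $K^2=3(2a-3)^2$ and $p_g=\binom{a-1}2+\binom{2a-1}2$. For large $a$ its automorphism group has order $3$, and all its curves have canonical degree at least $2a-3$.

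\medskip

The idea of the proof comes from key varieties. Neves and Pignatelli \cite{NP} obtained the deformations of the tertiary Burniat surfaces by postulating that an \'etale cover lies on a Fano $3$-fold. The resulting universal covers have $K^2=48$ and $\chi=16$, so they are on the line $K^2=4\chi-16$ of Corollary~\ref{cor: line}. We show that, for large $p_g$, the numerical invariants force the existence of a key $3$-fold.

Following Reid \cite{R2}, we look for it in an intersection of quadrics. The quadrics through the canonical image do not serve, since already on the line $K^2=4\chi-16$ they may cut out the surface. So we first project from osculating spaces. If two canonical curves have a common $m$-fold point, they lose $m^2$ of their other intersection points. The Cayley--Bacharach relation on the remaining points survives for the canonical forms vanishing to order $\frac23m$, and these have codimension only about $\frac29m^2$. As $1>4\cdot\frac29$, repeating this operation brings us into the range where Castelnuovo theory produces a curve.

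Section~\ref{sec: curve} constructs this curve. Section~\ref{sec: base points} studies canonical systems with general multiple base points. In Section~\ref{sec: key} we obtain the $3$-fold and its ruling. In Section~\ref{sec: double} we find the involution and prove the results stated above.

\medskip

\noindent\emph{Conventions.} Points of $\PP(A)$ are linear functionals on $A$ up to scalars. If $A$ and $B$ are spaces of sections or functions, $AB$ is the span of the products, and $A^2=AA$.

\section{The construction of $X$}\label{sec: curve}

Let $\kk$ be an algebraically closed field of characteristic $0$, let $\Gamma$ be a set of $d$ points, and let $A\subset\kk^\Gamma$ be a subspace of dimension $n$.

\begin{df}
We call $A$ \emph{symmetric} if for every permutation $\pi$ of $\Gamma$ there is an automorphism $\iota$ of $\kk$ such that $v\mapsto\iota\circ v\circ\pi^{-1}$ preserves $A$.
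\end{df}

In this case the evaluations at any $n$ points of $\Gamma$ are linearly independent, and we regard $\Gamma$ as a subset of $\PP(A)$. Given $\omega\in(\kk^*)^\Gamma$, write $\int f=\sum_\gamma\omega(\gamma)f(\gamma)$ and $A^\perp=\{f\mid\int fA=0\}$. A nonzero element of $A^\perp$ has more than $n$ nonzero values. If $A^2\subset A^\perp$, then $d\ge2n$.

\begin{theorem}\label{thm: curve}
Assume that $A$ is symmetric, that $A^2\subset A^\perp$ and that $d\le4n-7$. Then $\Gamma$ lies on an irreducible curve $X\subset\PP(A)$ of degree at most $d-2n$. This curve has geometric genus less than $n$ and lies on every quadric through $\Gamma$.
\end{theorem}

This is an instance of what the Eisenbud--Harris conjecture predicts \cite{H}. The pencils of hyperplanes through $n-2$ points, from which we start, go back to Castelnuovo and Fano, and the use of symmetric position is due to Petrakiev \cite{Pe}. We shall deform these pencils and show that their base points move along a curve.

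\begin{notation}
Put $u=4n-d-2\ge5$. Choose $Q\subset\Gamma$ with $n-1$ points and a further point $o$. Let $h_0$ and $x_q$ ($q\in Q$) be the basis of $A$ dual to $o$ and the points of $Q$. Let $\zeta_o,\zeta_q$ be indeterminates, and set
\[
\FF=\kk(\zeta),\quad R=\FF[[t]],\quad\LL=\FF((t)),\qquad h=h_0+t\Big(\zeta_oh_0+\sum_{q\in Q}\zeta_qx_q\Big).
\]
Subscripts $\FF,R,\LL$ denote extension of scalars. The value $h(\gamma)$ is a unit of $R$ for $\gamma\notin Q$, and $h(q)=t\zeta_q$. Every permutation of $Q$ lifts to a semilinear automorphism of $R^\Gamma$ which preserves $A_R$, fixes $t,h_0,h$, and permutes the $x_q$ and the $\zeta_q$. We refer to this as \emph{symmetry}.
\end{notation}

\begin{lemma}\label{lemma: pencil}
Let $p\in Q$ and $D=Q\setminus\{p\}$. There are unique $\tau_r\in R$, $r\in D$, such that, for
\[
y_p=x_p+\sum_{r\in D}t\zeta_r\tau_rx_r,\qquad E_p=\{a\in A_R\mid ay_p\in hA_R\},
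\]
some element of $E_p$ is a unit at every point of $D$. Moreover the constant terms $\theta_r=\tau_r(0)$ are distinct elements of $\kk$.
\end{lemma}

\begin{proof}
Write $y=y_p$. Let $y^\flat,h^\flat\in R^\Gamma$ be obtained from $y,h$ by dividing the value at each $r\in D$ by $t\zeta_r$. Thus $y^\flat(r)=\tau_r$ and $h^\flat(r)=1$, and at each point of $\Gamma$ one of $y^\flat,h^\flat$ is a unit. For $(a,a')\in A_R\oplus A_R$ put $\Phi(a,a')=ay^\flat-a'h^\flat$, and define
\[
\Lambda_k=\{\Phi\equiv0\bmod t^k\},\qquad\Lambda_k'=\Lambda_k\cap\{\Phi\equiv0\bmod t^{k+1}\text{ outside }D\}.
\]
Starting from $\tau=0$, we correct $\tau$ at order $k=0,1,\dots$ so that $\Lambda_{k+1}=\Lambda'_k$. Assume that this has been done at all orders less than $k$.

For $(a,a')\in\Lambda_k$, the coefficient of $t^k$ in $ay-a'h$ lies in $A_\FF^\perp$ and vanishes on $D$. Hence $\dim_\FF\Lambda_k/\Lambda_k'\le d-2n+2$. By the inductive hypothesis, the elements of $\Lambda'_k$ divisible by $t$ form $t\Lambda_k$. So the reduction $\overline{\Lambda'_k}$ modulo $t$ has dimension at least $2n-(d-2n+2)=u$. Its elements satisfy $ax_p=a'h_0$, hence are determined by $a$. The forms vanishing on $D$ have dimension $2<u$. Therefore $a(r)\ne0$ for some element of $\overline{\Lambda'_k}$ and some $r\in D$. By symmetry there is such an element for every $r\in D$.

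Let $(a,a'),(b,b')\in\Lambda'_k$ and $w=ab'-a'b\in A_R^\perp$. Then
\[
b\,\Phi(a,a')-a\,\Phi(b,b')=h^\flat w,\qquad b'\Phi(a,a')-a'\Phi(b,b')=y^\flat w .
\]
So $w\equiv0\bmod t^{k+1}$ outside $D$. Since $|D|\le n$, the same holds on $D$. The first identity now shows that there are unique $\delta_r\in\FF$ with
\[
\Phi(a,a')(r)\equiv t^k\delta_ra(r)\bmod t^{k+1}\quad\text{for all }(a,a')\in\Lambda'_k .
\]
Replace $\tau_r$ by $\tau_r-t^k\delta_r$. Outside $D$ this changes $\Phi$ by a multiple of $t^{k+1}$. So the modules considered so far are unchanged, and now $\Lambda_{k+1}=\Lambda'_k$. The correction respects symmetry, because the $\delta_r$ are unique.

In the limit, by the theory of elementary divisors, $\ker\Phi$ has the same reduction as $\Lambda_k$ for large $k$. This proves existence.

For uniqueness, let $ay=a'h$ and $b\tilde y=b'h$ be two solutions, with $a,b$ units on $D$, and suppose that $\tau\equiv\tilde\tau\bmod t^k$. Then $w=ab'-a'b$ satisfies $hw=ab(\tilde y-y)$ and $yw=a'b(\tilde y-y)$. As before $w\equiv0\bmod t^{k+1}$, first outside $D$ and then on $D$. Since $w(r)=a(r)b(r)(\tilde\tau_r-\tau_r)$, we get $\tau\equiv\tilde\tau\bmod t^{k+1}$.

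Finally, $\overline{\Lambda'_0}=\{ax_p=a'h_0\}$ is defined over $\kk$, and on it $a'(r)=\theta_ra(r)$. So $\theta_r\in\kk$. If two of the $\theta_r$ coincide, then by symmetry all have the same value $\theta$. The map $(a,a')\mapsto a'-\theta a$ is injective on $\overline{\Lambda'_0}$, because $h_0(a'-\theta a)=a(x_p-\theta h_0)$ and $d\ge2n$. Its image vanishes on $D$, which contradicts $u>2$.
\end{proof}

Let $P_p=\Span{h,y_p}\subset A_\LL$, and consider the bilinear form $(f,g)=\int fg/h$ on $\LL^\Gamma$. The hypothesis $A^2\subset A^\perp$ gives
\begin{equation}\label{eq: orth}
(aA_\LL,\,P_pA_\LL)=0\qquad\text{for }a\in E_p .
\end{equation}
If $a,b\in A_R$ are units on a subset $D'\subset Q$, then
\begin{equation}\label{eq: gram}
\text{the matrix }\big((ax_r,bx_s)\big)_{r,s\in D'}\text{ is invertible,}
\end{equation}
because its diagonal entries have a simple pole and its other entries lie in $R$.

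\begin{lemma}\label{lemma: net}
Let $p\ne q$ in $Q$, and let $U=\Span{h,y_p,y_q}\subset A_\LL$. Every $\kk$-derivation $\partial$ of $\LL$ with $\partial h\in U$ satisfies $\partial U\subset U$.
\end{lemma}

\begin{proof}
Put $D'=Q\setminus\{p,q\}$. We first find $a\in E_p\cap E_q$ which is a unit on $D'$. The form $(\ ,\ )$ is nondegenerate on $A_\LL^\perp/hA_\LL$, which has dimension $d-2n$. The image of $y_pA_\LL$ in this space has dimension $n-\rk E_p$. Take $b\in E_q$ a unit on $D'$. By (\ref{eq: orth}) and (\ref{eq: gram}), the $n-3$ elements $bx_r$, $r\in D'$, are independent modulo $P_pA_\LL$. By (\ref{eq: orth}), $E_py_q$ is orthogonal to them and to $y_pA_\LL$. So its image has rank at most
\[
(d-2n)-(n-\rk E_p)-(n-3)=\rk E_p-(u-1).
\]
It follows that
\begin{equation}\label{eq: rank}
\rk(E_p\cap E_q)\ge u-1\ge4 .
\end{equation}
The module $E_p\cap E_q$ is saturated in $A_R$, and the forms vanishing on $D'$ have dimension $3$. So its reduction does not vanish on $D'$, and by symmetry it contains the required $a$.

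Let $y$ be $y_p$ or $y_q$. Differentiating $ay=a'h$ gives $a\,\partial y\in UA_\LL$. By (\ref{eq: orth}), $(a\,\partial y,ax_r)=0$ for $r\in D'$. These $x_r$ span a complement of $U$, so (\ref{eq: orth}) and (\ref{eq: gram}) give $\partial y\in U$.
\end{proof}

The elements $h$ and $y_p$, $p\in Q$, form a basis of $A_R$. For $r\in Q$ let $z_r$ be the functional with kernel $H_r=\Span{h,\,y_p\mid p\ne r}$, normalized by $x_r(z_r)=1$. It reduces to the point $r$ modulo $t$, and
\[
w_r:=h_0(z_r)=-\zeta_rt+\cdots .
\]
The map $\partial\mapsto\partial h$ from derivations to $A_\LL$ is onto. So a derivation with $\partial h\in H_r$ is a sum of derivations for which $\partial h$ is a multiple of $h$ or of a single $y_q$, $q\ne r$. Each of these preserves $H_r$, by Lemma~\ref{lemma: net}. Thus the derivations which kill $z_r$ have codimension at most one. As $z_r$ is not constant, it is a generic point of an irreducible curve $X_r\subset\PP(A)$ defined over $\kk$.

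The arc $z_r$ determines a branch of $X_r$ at $r$, with parameter $w_r$. The equation $y_p(z_r)=0$ shows that $x_p/h_0$ takes the value $\theta_r$ at the centre of this branch. The $z_r$ are algebraically independent, because the $\zeta_r$ are. The pencil $P_p$ is the annihilator of the $z_r$ with $r\in D$.

\begin{lemma}\label{lemma: span}
Let $X'\subset\PP(A)$ be a curve defined over $\kk$. Over any extension of $\LL$, a point of $X'$ in the span of the $z_r$, $r\in D$, is one of these $z_r$.
\end{lemma}

\begin{proof}
Choose derivations with $\partial_rw_s=\delta_{rs}$. The restrictions of the functionals $\partial_rz_r$ to $P_p$ are pairwise independent, since the $\theta_r$ are distinct. Let $z=\sum c_rz_r$ lie on the cone over $X'$. All the $\partial_rz$ lie in a $2$-dimensional space containing $z$. So their restrictions to $P_p$, which are those of $c_r\partial_rz_r$, are proportional. Hence only one $c_r$ is nonzero.
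\end{proof}

\begin{lemma}\label{lemma: indep}
The curve $X_r$ depends only on the point $r\in\Gamma$.
\end{lemma}

\begin{proof}
It suffices to compare $Q=D\cup\{p\}$ with $Q'=D\cup\{p'\}$, where $r\in D$ and $p'\notin Q$. We use primes for the data attached to $Q'$. The form $h_0'$ is a multiple of $x_p-\theta h_0$, where $\theta=x_p(p')/h_0(p')$. This number is fixed by the symmetries permuting $D$. Since the $\theta_r$ are distinct, it differs from all of them. So $h'_0$ has a simple zero on each of our branches.

Hence the branch of $X_r$ has a unique $R'$-point $\tilde z_r$ with $h'(\tilde z_r)=0$, and its parameter is $c_r\zeta'_rt+\cdots$ with $c_r\in\kk^*$. The fields generated by $(z_r)_{r\in D}$ and by $(\tilde z_r)_{r\in D}$ are then isomorphic as valued fields. In both cases the valuation is the order of a power series in the parameters.

The relations $ay=a'h$ form the kernel of $(P_p\cap A_R)\otimes A\to R^\Gamma$. This map is defined over the valuation ring of that field, and kernels commute with flat base change. So the annihilator $\tilde P$ of the $\tilde z_r$ also has a relation whose coefficients do not both vanish modulo $t$ at any point of $D$.

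Now $\tilde P$ has a basis $h',y'$ with $y'$ of the shape required in Lemma~\ref{lemma: pencil}. In a relation $ay'=a'h'$ we have $a'(r)=\tau'_ra(r)$, so in the relation just found $a$ is a unit on $D$. By uniqueness $\tilde P=P'_{p'}$. Thus $z'_r$ lies in the span of the $\tilde z_s$. By Lemma~\ref{lemma: span} and reduction modulo $t$ it is $\tilde z_r$. Therefore $X'_r=X_r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: curve}]
Fix $D_0\subset\Gamma$ with $n-3$ points, and let $U$ be the net annihilated by a generic point $(z_r)$ of $\prod_{r\in D_0}X_r$. The points of the plane $\PP(U)$ are the pencils $P\subset U$. Let $\Delta\subset\PP(U)$ be the locus where $\dim PA$ is less than its generic value.

Let $q\notin D_0$, and choose $p$ so that $Q=D_0\cup\{p,q\}$ has $n-1$ points. We may identify $U$ with $\Span{h,y_p,y_q}$. Then $X_q$ projects onto a curve $Y_q\subset\PP(U)$ with generic point $P_p$. We claim that $Y_q\subset\Delta$. Otherwise every relation $ay_p=a'h$ deforms along with the pencil $\Span{h,y_p+\epsilon y_q}$, so that $ay_q\in P_pA_\LL$ for all $a\in E_p$. If $a(q)$ is a unit this contradicts (\ref{eq: orth}), because $(ay_q,ax_q)$ has a pole.

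By (\ref{eq: rank}), the space $A_0$ of functions $f$ on $\Gamma$ with $fU\subset A$ has dimension at least $u-1$. Along a general line $\{\Span{g,y+\lambda y'}\}$ of $\PP(U)$, the number $\dim PA-n$ is the rank of multiplication by $y+\lambda y'$, from $A/gA_0$ to the functions modulo $gA$. So the curves in $\Delta$ have total degree at most $n-u+1=d-3n+3$.

There are $d-n+3$ choices of $q$, so $Y_q=Y_{q'}$ for some $q\neq q'$. Lemma~\ref{lemma: span} then gives $X_q=X_{q'}$. Since $A$ is symmetric, all the curves $X_\gamma$ coincide with one curve $X\supset\Gamma$. Its projection from $n-3$ general points is birational onto $Y_q$ \cite[III.1]{ACGH}. Hence
\[
\deg X\le(n-3)+(d-3n+3)=d-2n .
\]
As $2\deg X<d$, the quadrics through $\Gamma$ contain $X$. As $\deg X<2(n-1)$, Clifford's theorem bounds the genus by $\deg X-n+1<n$.
\end{proof}

\section{Multiple base points}\label{sec: base points}

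Suppose that Theorem~\ref{thm: main} fails for some $\varepsilon$. Then there is a sequence of counterexamples $S$ for which $N=p_g$ and the least genus of a fibration tend to infinity, and
\[
K^2/N\to\kappa\le\tfrac{21}5-\varepsilon .
\]
We work with this sequence until the end of the proof, discarding finitely many terms when necessary. Put $V=H^0(K_S)$. A subspace of $V$ is \emph{large} if its dimension is at least $\eta N$, for some $\eta>0$ independent of $S$.

We use repeatedly the differentiation of sections with respect to a parameter, as in \cite{EKL,GH2}. Let $s_x$ be a holomorphic family of members of a linear system, with $s_x$ vanishing to order $j$ at $x$. Then $\partial s_x/\partial x_i$ is again a member. It vanishes to order $j-1$, and its term of degree $j-1$ is, up to sign, a partial derivative of the leading form of $s_x$. In particular, \emph{at a general point the space of leading forms is closed under differentiation}.

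\begin{lemma}\label{lemma: mu}
The least canonical degree of a curve moving in a covering family of $S$ tends to infinity. The largest multiplicity $\mu$ of a canonical curve at a general point is $o(N)$.
\end{lemma}

\begin{proof}
An irreducible moving curve $F$ has $F^2\ge0$. If $KF$ stays bounded, the index theorem gives $F^2=0$. Then $F$ is a fibre of a fibration of bounded genus, which is excluded.

Let $j=\lfloor\sqrt{K^2}\rfloor+1$, and assume $\mu>j$. As $j^2>K^2$, the canonical curves with a $j$-fold point at a general $x$ have a fixed component $F$ through $x$. These curves form a divisor $\mathcal F\subset S\times S$ which dominates the second factor. Let $s_x\in V$ have multiplicity $\mu$ at $x$. Its derivatives with respect to $x$ of order at most $\mu-j$ vanish on $\mathcal F$, and some $\partial/\partial x_i$ is transverse to $\mathcal F$ at a general point. So $s_x$ vanishes on $(\mu-j)F$. Hence $\mu-j\le K^2/KF=o(N)$.
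\end{proof}

A \emph{staircase} is a finite subset of $\NN^e$ which is closed under decreasing coordinates. For a plane staircase $\Delta$, let $\Delta^\circ$ be its part off the axes. Then $|\Delta^\circ|$ is the area of the union of the boxes $[0,a]$, $a\in\Delta$. So for nonempty plane staircases the Brunn--Minkowski inequality gives
\begin{equation}\label{eq: BM}
|\Delta+\Delta'|\ge\big(|\Delta^\circ|^{1/2}+|\Delta'^\circ|^{1/2}\big)^2,\qquad|\underbrace{\Delta+\dots+\Delta}_{j}|\ge j^2|\Delta^\circ| .
\end{equation}
We apply this to leading monomials, in the manner of Okounkov bodies \cite{LM}.

\begin{lemma}\label{lemma: jets}
Let $A\subset V$ be large.
\begin{enumerate}
\item For fixed $j$, $A$ separates $j$-jets at a general point.
\item The map $\varphi_A$ is generically finite, and $K^2\ge2\deg\varphi_A\cdot(\dim A-o(N))$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, all leading forms are killed by a nonzero homogeneous operator of order $j$ with constant coefficients. They then have dimension at most $j$ in each degree, so $\dim A\le j(\mu+1)=o(N)$.

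The leading monomials of $A$ form a staircase $\Delta$ with $|\Delta^\circ|\ge\dim A-2\mu-1$. By (\ref{eq: BM}), the image of $\varphi_A$ is a surface of degree at least $2|\Delta^\circ|$. This gives (2).
\end{proof}

By (1) and induction, \emph{general points of bounded multiplicities impose independent conditions on $A$, as long as the expected dimension stays above $\eta N$}.

\begin{lemma}\label{lemma: birational}
Every involution $\sigma$ of $S$ has $p_g(S/\sigma)\le K^2/6+o(N)$. The canonical map of $S$ is birational.
\end{lemma}

\begin{proof}
We may assume that the space $V^+$ of invariant forms is large. The degree of $\varphi_{V^+}$ is even. If it is at least $4$, apply Lemma~\ref{lemma: jets}. If it is $2$, then $S/\sigma$ has birational canonical map, and Castelnuovo's inequality \cite{Be} gives $K^2\ge2(3\dim V^+-7)$.

By Lemma~\ref{lemma: jets}, $\deg\varphi_V\le2$, and equality implies $\kappa\ge4$. In that case the canonical involution is central and acts on $V$ by a scalar. This scalar is $-1$ by the first assertion. So (\ref{eq: main}) holds, and $S$ is not a counterexample.
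\end{proof}

Let $\tilde S\to S$ be a resolution on which the moving part $|M|$ of the canonical system is free.

\begin{prop}\label{prop: base}
Let $x_1,\dots,x_l$ be general points, and let $m_i\le m$ be positive integers with $m$ fixed and $\sum\binom{m_i+2}2\le(1-\eta)N$. Then the subsystem of $|M|$ given by $V(-\sum m_ix_i)$ has no base points other than the $x_i$, and it defines a birational map.
\end{prop}

\begin{proof}
The second assertion follows from the first by adding a general simple point.

The $m_i$-jets at the $x_i$ are independent on $V$. If $y$ is another base point, evaluation at $y$ is a sum $\sum_{i\in I}\phi_i$ of nonzero functionals, with $\phi_i$ of order less than $m_i$ at $x_i$. Let $Z$ be an irreducible family of such tuples $((x_i)_{i\in I},y)$ which dominates $S^I$.

Suppose that the projection of $Z$ to the $y$-coordinate has positive dimensional general fibres. Differentiating along a fibre gives $\sum\dot\phi_i=0$, where $\dot\phi_i$ has order at most $m_i$. It is nonzero if $\dot x_i\neq0$, and this contradicts independence. So $|I|=1$, and $Z$ is a surface which is generically finite over both factors. In particular, every system as in the statement has a finite base locus.

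Near a general point $(x,y)\in Z$ we now have $v(y)=(\mathcal Dv)(x)$ for all $v\in V$, where $\mathcal D$ is a differential operator of order less than $m$. Choose $(y,y')\in Z$, with operator $\mathcal D'$. A form vanishing to order $\nu$ at $x$ vanishes to order $\nu-2m$ at $y$ and $y'$. If $y'\ne x$, take a fixed $\nu\gg m$ and impose $l'=\lfloor1.7N/\nu^2\rfloor$ general $\nu$-fold points. The base locus being finite, we obtain
\[
K^2\ge M^2\ge3l'(\nu-2m)^2>5N,
\]
which is false. So $y'=x$, and $\mathcal D'\mathcal D$ is the identity on $V$. By Lemma~\ref{lemma: jets} it is the identity operator. Then $\mathcal D$ has order $0$ and $\varphi_V(x)=\varphi_V(y)$, contrary to Lemma~\ref{lemma: birational}.
\end{proof}

\section{A key variety}\label{sec: key}

\begin{notation}\label{not: lambda}
Let $\lambda_0=\max\{0,9(\kappa-4)\}$, so that $\lambda_0<\frac95$. Fix a compact interval of positive length inside $(\lambda_0,\min\{\frac95,\lambda_0+\varepsilon\})$. Fix a large even integer $\alpha$ and put $m=\frac32\alpha$. Let $l$ be any integer such that $\lambda=lm^2/N$ lies in the interval. For a set $T=\{x_1,\dots,x_l\}$ of general points define
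\[
A=A(T)=V\Big(-\alpha\sum x_i\Big),\qquad B=V\Big(-m\sum x_i\Big),\qquad n=\dim A .
\]
Let $\Sigma\subset\PP(A)$ be the image of $S$, which is birational to $S$. Let $\mathcal H$ be the scheme cut out by the quadrics through $\Sigma$.

We write $a\lesssim b$ for $a\le b+\delta N$, where $\delta>0$ can be made arbitrarily small by the choice of the auxiliary constants ($\alpha$, and later $\nu$ and $\eta$).
\end{notation}

The $m$-jets at the $x_i$ are independent on $V$. Taking products, $V^2$ maps onto $\bigoplus\OO_{x_i}/\mm^{2m}$. Thus $n=N-l\binom{\alpha+1}2$ and
\[
\dim A^2\le h^0(2K)-l\tbinom{2\alpha+1}2\lesssim\big(\kappa+1-\tfrac89\lambda\big)N .
\]
Since $n$ is $(1-\frac29\lambda)N$ up to a small error, we obtain
\begin{equation}\label{eq: square}
6n-\dim A^2\gtrsim\big(5-\kappa-\tfrac49\lambda\big)N>\varepsilon N,\qquad\dim A^2-5n\lesssim\big(\kappa-4+\tfrac29\lambda\big)N .
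\end{equation}

\begin{prop}\label{prop: exists}
$\mathcal H$ contains an irreducible variety $W\supsetneq\Sigma$.
\end{prop}

\begin{proof}
Let $\Span{s_1,s_2}$ be a general pencil in $B$. At each $x_i$ its two generators have $m$-fold points without common tangents, so $\mm^{2m-1}\subset(s_1,s_2)$. By Proposition~\ref{prop: base}, their other common zeros on $\tilde S$ form a reduced set $\Gamma$ of $d=M^2-lm^2$ points. This set is a general codimension $2$ linear section of the birational image $\varphi_B(S)$. Hence it spans that linear space, and its monodromy group is the full symmetric group \cite[III.1]{ACGH}.

For $v_1,v_2,v_3\in V$, apply the residue theorem \cite[Chapter~5]{GH1} to the $2$-form $v_1\cdot(v_2/s_1)\cdot(v_3/s_2)$. If the $v_j$ lie in $A$, their product lies in $\mm^{2m}$ at each $x_i$, and so the residues there vanish. We obtain a relation
\[
\sum_{\gamma\in\Gamma}\omega(\gamma)\,(v_1v_2v_3)(\gamma)=0\qquad(v_1,v_2,v_3\in A)
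\]
with all $\omega(\gamma)\ne0$. Here values are taken after dividing by a fixed element of $A$.

Suppose that $v_1\in A$ vanishes on $\Gamma$. Then the residues at the $x_i$ add up to zero for all $v_2,v_3\in V$. As $V^2$ maps onto $\bigoplus\OO_{x_i}/(s_1,s_2)$, local duality gives $v_1\in(s_1,s_2)$ at each $x_i$. So $v_1\in B$, and hence $v_1\in\Span{s_1,s_2}$. Thus $A|_\Gamma$ has dimension $n-2$.

Take the generic pencil, over the algebraic closure $\kk$ of the function field of the Grassmannian. Then $A|_\Gamma$ is symmetric. Moreover $4n-d\gtrsim(4-\kappa+\frac19\lambda)N$, and this coefficient is positive. So Theorem~\ref{thm: curve} gives an irreducible curve $X$ over $\kk$ with
\[
\Gamma\subset X\subset\mathcal H\cap\{s_1=s_2=0\}.
\]
Let $W$ be the smallest complex subvariety of $\PP(A)$ containing $X$. It contains $\Sigma$, since a point of $\Gamma$ is a generic point of $\Sigma$. It differs from $\Sigma$, since such a point is isolated in $\Sigma\cap\{s_1=s_2=0\}$.
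\end{proof}

\begin{prop}\label{prop: smooth}
At a general point of $\Sigma$, the scheme $\mathcal H$ is smooth of dimension $3$. Hence $W$ is a $3$-fold, and it is the only component of $\mathcal H$ containing $\Sigma$.
\end{prop}

\begin{proof}
Trivialize $K_S$ near a general point $y$. A tangent vector to the cone over $\mathcal H$ at $y$ is a functional $\tau$ on $A$ such that $vv'\mapsto v(y)\tau(v')+\tau(v)v'(y)$ is well defined on $A^2$. Suppose that there are two such vectors $\tau_1,\tau_2$, holomorphic in $y$ and independent modulo the functionals of order at most $1$ at $y$. We show that $\dim A^2\gtrsim6n$, contrary to (\ref{eq: square}).

Fix a large integer $\nu$, and let $A_j\subset A$ consist of the forms vanishing to order $\nu$ at $j$ general points. While $\dim A_j\ge\eta N$, we have $\dim A_j/A_{j+1}=c_\nu:=\binom{\nu+1}2$. So it is enough to prove, in this range, that
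\begin{equation}\label{eq: drop}
\dim A_j^2/A_{j+1}^2\ge6c_\nu-O(\nu).
\end{equation}
Let $y$ be the $(j+1)$-st point and $(\OO,\mm)$ its analytic local ring.

\smallskip\noindent
\emph{Case 1: no nonzero combination of $\tau_1,\tau_2$ is a functional of order at most $\nu$ at $y$.}
Then $\tau_1,\tau_2$ and the $\nu$-jets at $y$ are still independent on $A_j$. To see this, take $j+2$ general points. Their $\nu$-jets and those at $y$ span a direct sum in $A^*$. The part of $\Span{\tau_1,\tau_2}$ lying in this sum has dimension at most $2$ and meets the summand of $y$ trivially. So it projects injectively to the summands of some two of the $j+2$ points. The other $j$ points have the required property.

Map $A$ to $\OO'=\OO[e_1,e_2]/(e_1,e_2)^2$ by $v\mapsto v+\tau_1(v)e_1+\tau_2(v)e_2$. This induces a map $A^2\to\OO'$ compatible with products. Let $J=\mm^\nu\OO'+(e_1,e_2)$. Then $A_j$ maps onto $\OO'/J$, and by the independence just proved $A_{j+1}$ generates $J$. So $A_j^2/A_{j+1}^2$ maps onto $\OO'/J^2$. The latter has length $\binom{2\nu+1}2+2c_\nu$, which gives (\ref{eq: drop}).

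\smallskip\noindent
\emph{Case 2: some combination is a differential operator $\mathcal D$ of bounded order $k\ge2$.}
Increase $\nu$ so that $\nu\gg k$. Let $\beta(v\otimes v')=v\,\mathcal Dv'+v'\mathcal Dv$, and let $I\subset\OO\otimes\OO$ be the kernel of multiplication. As $k\ge2$, we have $\beta(I)\ne0$. Choose $\varrho$ with $\beta(\varrho)\ne0$ in the highest possible power of $I$. Then $\beta(g\varrho)=g\beta(\varrho)$ for $g\in\OO$, so $\beta(I)=\OO$ at a general point. Since $A_j$ separates $2\nu$-jets, multiplication and $\beta$ give a surjection
\[
A_j^2/A_{j+1}^2\to\OO/\mm^{2\nu}\oplus\OO/\mm^{2\nu-k}.
\]
This again gives (\ref{eq: drop}).
\end{proof}

\begin{prop}\label{prop: lines}
Exactly one line of $W$ passes through a general point of $W$.
\end{prop}

\begin{proof}
Let $G=\bigoplus G_i\subset\CC[\xi_1,\xi_2,\xi_3]$ be the space of leading forms of $A$ at a general point $w\in W$. It has dimension $n$. Specializing $w$ to a general point of $\Sigma$ shows that $G_i=0$ for $i>\mu$.

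The space $G_2^\perp$ of quadratic operators which kill $G_2$ kills all of $G$. It does not contain two coprime forms, for otherwise $\dim G_i\le4$ for all $i$ and $n\le4(\mu+1)$. A line of $W$ through $w$ gives a square in $G_2^\perp$, so there is at most one line. Conversely, a square in $G_2^\perp$ is an asymptotic direction. The line with this direction lies on every quadric through $W$. So it lies in $\mathcal H$, and hence in the component $W$.

Suppose then that $G_2^\perp$ contains no square. In suitable coordinates it is
\[
0,\qquad\Span{\partial_1\partial_2},\qquad\Span{\partial_1\partial_2+\partial_3^2}\qquad\text{or}\qquad\Span{\partial_1\partial_3,\partial_2\partial_3}.
\]
In each case, for the lexicographic order with $\xi_3$ first, the three squares $\xi_i^2$ belong to the staircase $\Delta\subset\NN^3$ of initial monomials of $G$. Also $|\Delta|=n$ and $|\Delta+\Delta|\le\dim A^2<6n$.

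Let $p_i$ be the number of points of $\Delta$ whose $i$-th coordinate is $0$. Renumber so that $p_1\le p_2\le p_3$. The second axis contains at least $p_3/(\mu+1)$ points of $\Delta$. Adding them to the points counted by $p_2$ gives $p_2p_3\le6n(\mu+1)$. Hence $p_1,p_2=o(N)$.

Slice $\Delta$ by the third coordinate into plane staircases $\Delta_0\supset\dots\supset\Delta_s\neq\emptyset$, where $s\ge2$. Put $r_i=|\Delta_i^\circ|^{1/2}$, so that $\sum r_i^2\ge n-o(N)$. The slices of $\Delta+\Delta$ contain $\Delta_i+\Delta_i$ and $\Delta_{i-1}+\Delta_i$, and the slice at height $2$ also contains $\Delta_0+\Delta_2$. By (\ref{eq: BM}),
\begin{align*}
|\Delta+\Delta|&\ge4r_0^2+(r_0+r_1)^2+\max\{4r_1^2,r_0^2\}+\sum_{i=2}^s\big((r_{i-1}+r_i)^2+4r_i^2\big)\\
&\ge5r_0^2+2r_0r_1+2r_1^2+\max\{4r_1^2,r_0^2\}+7\sum_{i=2}^sr_i^2\ \ge\ 6\sum_{i=0}^sr_i^2 .
\end{align*}
For the last step, treat $r_0\ge2r_1$ and $r_0\le2r_1$ separately. So $\dim A^2\ge6n-o(N)$, contrary to (\ref{eq: square}).
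\end{proof}

\section{The double cover}\label{sec: double}

Let $Y$ be the surface which parametrizes the lines of Proposition~\ref{prop: lines}. The universal line over $Y$ maps birationally onto $W$. This map is an isomorphism over a general point of the divisor $\Sigma$, because $W$ is smooth there. We obtain a rational map $\pi_T\colon S\dashrightarrow Y$, which is dominant since $S$ is not ruled. Let $k_l$ be its degree.

\begin{lemma}
$k_l\ge2$.
\end{lemma}

\begin{proof}
If $k_l=1$, there is a rational map $W\dashrightarrow\tilde S$ which inverts $\varphi_A$ at the general point of $\Sigma$. It sends the curve $X$ of Proposition~\ref{prop: exists} onto an irreducible curve $C\supset\Gamma$ of geometric genus $g<n-2$. Some member of the pencil $\Span{s_1,s_2}$ does not contain $C$, so $MC\ge d$. On the other hand $C$ moves in a covering family, so
\[
MC\le K_{\tilde S}C\le2g-2<2(n-2)\le d,
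\]
a contradiction.
\end{proof}

\begin{prop}\label{prop: two}
For some $l$ as in Notation~\ref{not: lambda} we have $k_l=2$.
\end{prop}

\begin{proof}
Suppose that $k_l\ge3$ for all $l$. Let $F_T=\pi_T^*\CC(Y)\subset\CC(S)$, and let $T'$ be obtained by adding a general point to $T$. A general fibre of $\pi_T$ has collinear images in $\PP(A(T))$, hence also in $\PP(A(T'))$. The resulting lines are trisecant, so they lie on all the quadrics through the image of $S$. By Propositions~\ref{prop: smooth} and~\ref{prop: lines}, they form the ruling attached to $T'$. Therefore $F_{T'}\subset F_T$ and $k_l\mid k_{l+1}$.

We have $k_l\le\deg\Sigma\le K^2$, and the range of $l$ has length proportional to $N$. So $k_l=k_{l+1}$ for some $l$. Exchanging the points of $T$ one at a time, we see that for this $l$ the field $F=F_T$ does not depend on the general set $T$. The $F$-span of $A(T)$ is $2$-dimensional and equals that of $A(T')$, so it does not depend on $T$ either. By the independence of jets at $l+1$ general points, no nonzero functional on $V$ kills all the spaces $A(T)$. So they span $V$, and
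\[
V\subset Fv_0\oplus F\theta v_0
\]
for some $v_0,\theta v_0\in V$. Since $\varphi_V$ is birational, $\CC(S)=F(\theta)$. In particular $1,\theta,\theta^2$ are independent over $F$.

Regard elements of $V$ as pairs of functions on $Y$. Expand them at a general point $y\in Y$, using a transcendence basis of $F$ as coordinates and a monomial order which refines the order of vanishing. For $a\in\NN^2$, let $V_a\subset\CC^2$ be the space of leading coefficients with exponent $a$. By differentiation, $V_a$ grows as $a$ decreases. So
\[
\Delta_0=\{a\mid V_a\ne0\}\ \supset\ \Delta_1=\{a\mid V_a=\CC^2\}
\]
are staircases. Their coordinates are at most $\mu$, and $|\Delta_0|+|\Delta_1|=N$.

Each $V_a$ is the specialization at $y$ of a subspace of $F\oplus F\theta$. So for $a\in\Delta_0$ there is $v_a\in V$ with leading exponent $a$ at every point of $\pi_T^{-1}(y)$. For each sum of $j$ elements of $\Delta_0$, choose a corresponding product of $j$ forms $v_a$, and multiply it by $v_0^2$, $\theta v_0^2$ and $\theta^2v_0^2$. As $\theta$ separates the points over $y$, these sections of $(j+2)K$ are independent. Letting $j\to\infty$ and using (\ref{eq: BM}), we get $K^2\ge6|\Delta_0^\circ|$. It follows that $|\Delta_1|\ge\frac3{10}N-o(N)$.

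Now expand the elements of $V^2$ as triples of functions on $Y$. Their spaces of leading coefficients have dimension at least $1$, $2$ and $3$ on $\Delta_0+\Delta_0$, $\Delta_0+\Delta_1$ and $\Delta_1+\Delta_1$ respectively. By (\ref{eq: BM}),
\begin{align*}
K^2+\chi\ge\dim V^2&\ge|\Delta_0+\Delta_0|+|\Delta_0+\Delta_1|+|\Delta_1+\Delta_1|\\
&\ge5N+2|\Delta_1|-o(N)\ \ge\ \tfrac{28}5N-o(N).
\end{align*}
This contradicts $\kappa<\frac{21}5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Take $l$ with $k_l=2$. The involution $\sigma$ defined by $\pi_T$ is biregular, as $S$ is minimal. Since $\Aut(S)$ is finite, $\sigma$ does not depend on the general set $T$. The construction is equivariant under $\Aut(S)$, so $\sigma$ is central. It remains to prove (\ref{eq: main}).

Let $V=V^+\oplus V^-$ be the eigenspace decomposition, and let $b$ be the smaller of the two dimensions. The line joining $y$ and $\sigma y$ lies in $\mathcal H$. Hence
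\[
\beta(vv')=v(y)v'(\sigma y)+v(\sigma y)v'(y)
\]
is well defined on $A^2$. We filter $A$ by subspaces $A_j$ as in Proposition~\ref{prop: smooth}, now in two stages.

In the first stage we impose vanishing to order $\nu$ at general pairs $y,\sigma y$. We continue while the expected dimensions of what remains of $A$, $V^+$ and $V^-$ are all at least $\eta N$. Lemma~\ref{lemma: jets}, applied to the two eigenspaces, shows that the $2\nu$-jets at a new pair $y,\sigma y$ are independent on what remains of $V$. The general points of $T$ impose independent conditions on the kernel of these jets, so the jets are also independent on $A_j$. Thus the germs at $y$ and at $\sigma y$, together with $\beta$, give a surjection
\[
A_j^2/A_{j+1}^2\to(\OO/\mm^{2\nu})^{3}.
\]
At each step $\dim A_j$ falls by $2c_\nu$, and $\dim A_j^2$ falls by at least $12c_\nu-O(\nu)$. Up to a small error, this stage uses $\min\{n,2b\}$ dimensions of $A$.

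In the second stage we impose vanishing to order $\nu$ at single general points $y$. By the same reasoning, evaluation at $\sigma y$ is independent of the $\nu$-jets at $y$ on $A_j$. This functional is a tangent vector to the cone over $\mathcal H$. The count of Case~1 in Proposition~\ref{prop: smooth}, with one tangent vector, gives $\dim A_j^2/A_{j+1}^2\ge5c_\nu-O(\nu)$.

Altogether $\dim A^2\gtrsim5n+\min\{n,2b\}$. By (\ref{eq: square}), the minimum is $2b$ and $2b\lesssim(\kappa-4+\frac29\lambda)N$. Recall that $\lambda<\lambda_0+\varepsilon$. If $\kappa<4$, this forces $4-\kappa\le\frac29\varepsilon$. In all cases we obtain
\[
b\lesssim\Big(\tfrac32(\kappa-4)+\tfrac13\varepsilon\Big)N<\big(\tfrac3{10}-\varepsilon\big)N .
\]
By Lemma~\ref{lemma: birational}, $\dim V^->\frac3{10}N$. So $b=\dim V^+=p_g(S/\sigma)$, and (\ref{eq: main}) holds. This contradicts the choice of the sequence.
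\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: line}]
Consider a sequence of surfaces with $K^2\le4\chi+e$, along which $\chi$ and the least genus of a fibration tend to infinity. Theorem~\ref{thm: main} gives double covers $\pi\colon S\to Y=S/\sigma$ with $p_g(Y)=o(K^2)$. Let $k$ be the number of isolated fixed points of $\sigma$. The holomorphic Lefschetz formula reads
\begin{equation}\label{eq: lefschetz}
K^2-4\chi=K\cdot\pi^*K_Y-8\chi(\OO_Y)+k .
\end{equation}
If $Y$ is not ruled, let $Y_0$ be its minimal model. Then $K\cdot\pi^*K_Y$ is at least the canonical degree of the pull-back of $K_{Y_0}$.

If $Y_0$ is of general type, Noether's inequality gives $K_{Y_0}^2\ge\chi(\OO_Y)/4$. By the index theorem $K\cdot\pi^*K_Y\ge(K^2\chi(\OO_Y)/2)^{1/2}$. Since $1\le\chi(\OO_Y)=o(K^2)$, the right hand side of (\ref{eq: lefschetz}) tends to infinity.

If $Y_0$ is properly elliptic with fibre $F$, the canonical bundle formula gives $K_{Y_0}\equiv aF$ with $a\ge\max\{\chi(\OO_Y)-2,\frac1{42}\}$. By the first part of Lemma~\ref{lemma: mu}, the canonical degree of the pull-back of $F$ tends to infinity, and again so does (\ref{eq: lefschetz}).

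Hence $Y$ eventually has Kodaira dimension at most $0$. If the canonical map is birational, then $p_g(Y)>0$, so $Y_0$ is a K3 or an abelian surface. The last assertion now follows from (\ref{eq: lefschetz}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: pi1}]
Let $S_i\to S$ be a cofinal tower of finite \'etale Galois covers. Take any $\varepsilon>0$ with $K^2\le(\frac{21}5-2\varepsilon)\chi$. As $p_g(S_i)\ge\chi(S_i)-1$, Theorem~\ref{thm: main} applies to $S_i$ for large $i$.

Suppose that infinitely many $S_i$ have a fibration of genus at most $c$. By the index theorem it is unique once $K_{S_i}^2>8(c-1)^2$. It is then Galois invariant, and it descends to the lower levels of the tower with genus at most $c$. By uniqueness, all these fibrations lie over one fibration of $S$. Their general fibres cover those of $S$ with degree less than $c$. So a general fibre has finite image in $\pi_1^{\rm alg}(S)$.

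If this happens for no $\varepsilon$, then (\ref{eq: main}) holds on $S_i$ for large $i$. Letting $\varepsilon\to0$ gives $K^2\ge4\chi$. Moreover $p_g(S_i/\sigma)\le\frac3{10}\chi(S_i)+6$, whereas the quotient by a free involution has $p_g\ge\frac12\chi(S_i)-1$. So $\sigma$ is not a deck transformation. Being central, it descends to an involution of $S$.
\end{proof}

\end{document}
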